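\documentclass[11pt,draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\SZK}{\mathsf{SZK}}
\newcommand{\QSZK}{\mathsf{QSZK}}
\newcommand{\SD}{\mathrm{SD}}
\newcommand{\QSD}{\mathrm{QSD}}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}

\begin{document}
\title{Entropy Representations of $f$-Divergences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines how efficiently the total variation distance can be recovered
from entropies. The trace distance between two $n$-qubit states is shown to equal,
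within $\varepsilon$, a multiple of the difference between the von Neumann entropies
of two other states, at a cost polynomial in $n$ and $1/\varepsilon$. The best previous
cost was exponential in $1/\varepsilon$. The result extends to the fidelity, the
$E_\gamma$ divergence and a wide class of $f$-divergences. Consequently, the trace
distance can be polarized from any inverse-polynomial gap, and its estimation to
inverse-polynomial accuracy is complete for quantum statistical zero knowledge.
Shannon entropy is shown to behave differently. Among all black-box classical
constructions, the least cost for the total variation distance is
$2^{\Theta(1/\varepsilon)}$, and polynomial cost is possible for a symmetric
$f$-divergence only if $f$ is real analytic. Together with a new family of
$f$-divergence inequalities, this settles the polarization problem of Sahai and Vadhan
for relativizing proofs: for thresholds with $\alpha-\beta\ge1/\poly(n)$, Statistical
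Difference has a statistical zero-knowledge proof relative to every oracle if and only if
$\frac{\alpha(\alpha-\beta)}{\beta(1-\alpha)}=\Omega(1/\log n)$.
\end{abstract}

\section{Introduction}

Two kinds of information measures dominate the comparison of probability measures.
The total variation distance $T(P,Q)=\frac12|P-Q|$ gives the least error of a test based
on one observation. Entropy, and the divergences built from it, add up over independent
observations. Many arguments need to pass from one kind to the other, and this is a main
purpose of the $f$-divergence inequalities studied systematically by Sason and Verd\'u
\cite{SV16}. A typical example concerns the Jensen--Shannon divergence:\footnote{The
left side follows from Pinsker's inequality; for the right side, see
\cite[Corollary~1]{SV16}. Logarithms are natural unless a base is shown.}
\begin{align}\label{eq:JS}
T^2(P,Q)\le 2H\bigl(\tfrac12P+\tfrac12Q\bigr)-H(P)-H(Q)\le 2\log 2\cdot T(P,Q).
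\end{align}
Neither exponent in \eqref{eq:JS} can be improved, and the joint range of two
$f$-divergences is known exactly \cite{HV11}. One may still hope to remove the loss by
using the entropies of other random variables, generated from $P$ and $Q$. How
accurately can entropies determine $T(P,Q)$, and at what cost?

This question is at the center of the theory of statistical zero knowledge. The class
$\SZK$ consists of the problems that reduce to comparing the entropies of two
efficiently samplable distributions \cite{GV99}. Its quantum counterpart $\QSZK$ has
the same description with von Neumann entropy \cite{BST10}. Let $\SD_{\alpha,\beta}$
be the problem of deciding whether $T\ge\alpha$ or $T\le\beta$ for distributions given
by sampling circuits of length $n$, and let $\QSD_{\alpha,\beta}$ be the same problem for
quantum states. The {\em polarization problem} \cite[Section~6]{SV03} asks for which
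thresholds these problems belong to their respective classes. The following is known:
\begin{itemize}
\item \cite{SV03}, \cite{Wat02} $\SD_{\alpha,\beta}\in\SZK$ and
$\QSD_{\alpha,\beta}\in\QSZK$ for constants satisfying
\begin{align}\label{eq:square}
\alpha^2>\beta .
\end{align}
\item \cite{HR05} Condition \eqref{eq:square} is necessary for a restricted class of
constructions, called oblivious polarization methods.
\item \cite{BDRV19} By means of inequalities for the triangular discrimination and the
Jensen--Shannon divergence, $\SD_{\alpha,\beta}\in\SZK$ if
$\alpha^2-\beta\ge1/\poly(n)$. Quantum versions appear in \cite{Liu23,HL26}.
\item \cite{HL26} Both for distributions and for states, $T$ is within $\varepsilon$ of a
signed combination of entropies of mixtures, with coefficients of size
$2^{O(1/\varepsilon)}$. Hence both containments hold for all constants $\alpha>\beta$,
and more generally if
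\begin{align}\label{eq:HL}
\alpha-\beta=\Omega(1/\log n).
\end{align}
\item \cite{HL26} With an arbitrary inverse-polynomial gap, $\QSD_{\alpha,\beta}$ is
complete for $\mathsf{QIP}_{\rm bit}$, the class of problems with a two-message quantum
interactive proof in which the prover sends one bit. This class contains $\QSZK$. The
possibility that this version of the problem lies outside $\QSZK$ is discussed in
\cite{Liu23}.
\end{itemize}

The work of Hu and Liu \cite{HL26} is the closest to ours. It leaves open the range of
gaps between $1/\log n$ and $1/\poly(n)$. We show that the answers in this range are
opposite for the two entropies. For von Neumann entropy, the cost is polynomial in
$1/\varepsilon$, so that
\begin{align}\label{eq:mainq}
\QSD_{\alpha,\beta}\in\QSZK\quad\text{whenever }\alpha-\beta\ge1/\poly(n).
\end{align}
For Shannon entropy, no black-box construction avoids the exponential cost. The thresholds
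that can be handled are determined by
\begin{align}\label{eq:Pi}
\Pi(\alpha,\beta)\triangleq\frac{\alpha(\alpha-\beta)}{\beta(1-\alpha)} .
\end{align}
Condition \eqref{eq:square} reads $\Pi>1$. We prove that the necessary and sufficient
condition, relative to all oracles, is $\Pi=\Omega(1/\log n)$.

The paper is organized as follows.

Section~\ref{sec:def} defines the divergences, the notion of an entropy representation and
its cost, and states the results on zero knowledge that we use.

Section~\ref{sec:quantum} constructs a representation of the trace distance of polynomial
cost (Theorem~\ref{thm:main}). It embeds the amplitudes of the two states in a Hermitian
matrix, compresses that matrix, and recovers its spectrum from entanglement entropies.
The integral formula of \cite{SV16} then extends the result to other $f$-divergences.

Section~\ref{sec:classical} treats Shannon entropy. Its basic tool
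(Theorem~\ref{thm:tool}) shows that, for a suitable random pair $(P,Q)$, the output entropy
of any algorithm is controlled by the moments of a posterior bias. Inequalities between
these moments and the total variation distance lead to the optimal order of the cost
(Theorem~\ref{thm:cost}). The same tool shows that analyticity is necessary
(Theorem~\ref{thm:analytic}).

Section~\ref{sec:polar} derives the consequences for polarization
(Theorems~\ref{thm:qszk} and~\ref{thm:szk}). Three technical proofs are deferred to the
appendices.

\section{Basic Definitions}\label{sec:def}

Alphabets are finite, and $\|\cdot\|_p$ is the Schatten $p$-norm. For a Hermitian matrix
$A$, the positive part is $A_+$, and $\iota(A)$ is the number of positive eigenvalues.
The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Entropies and $f$-Divergences}

Shannon entropy is denoted by $H$, the binary entropy function by $h$, and von Neumann
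entropy by $S(\rho)=-\tr\rho\log\rho$. For states $\rho_0,\rho_1$ and $\gamma\ge1$, let
\begin{align}
E_\gamma(\rho_0\|\rho_1)=\tr(\rho_0-\gamma\rho_1)_+,\qquad
T(\rho_0,\rho_1)=E_1(\rho_0\|\rho_1)=\tfrac12\|\rho_0-\rho_1\|_1 .
\end{align}
Probability measures are the special case of diagonal states.

Let $f\colon(0,\infty)\to\mathbb{R}$ be convex with $f(1)=0$, let $f^\star(t)=tf(1/t)$,
and extend both to $0$ by continuity. The $f$-divergence
$D_f(P\|Q)=\sum_a Q(a)f\bigl(P(a)/Q(a)\bigr)$ satisfies \cite[Proposition~3]{SV16}
\begin{align}\label{eq:int}
D_f(P\|Q)=\int_{[1,\infty)}E_\gamma(P\|Q)\,f''(\dd\gamma)
+\int_{(1,\infty)}E_\gamma(Q\|P)\,(f^\star)''(\dd\gamma).
\end{align}
Here the second derivatives are read as measures. In this form \eqref{eq:int} is
Taylor's formula at $t=1$, and holds for every convex $f$. Following Hirche and
Tomamichel \cite{HT24}, we take \eqref{eq:int} as the definition of $D_f$ for quantum states.

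\subsection{Entropy Representations}

A {\em sampler} is a map $\mathsf{C}\colon\{0,1\}^n\to\{0,1\}^n$. It specifies the
distribution of its output under a uniform input. A {\em preparation} is a unitary $U$
on $2n$ qubits. Writing
\begin{align}\label{eq:prep}
U\ket{0}=\sum_{a,r\in\{0,1\}^n}X(a,r)\ket{a}\ket{r},
\end{align}
it specifies the state $\rho=XX^*$ of the first $n$ qubits, and $\|X\|_2=1$. A circuit
for the complex conjugate $\overline U$ is obtained by conjugating each gate of a circuit
for $U$.

\begin{definition}\label{def:rep}
Let $D$ be a function of two states, or of two probability measures.
\begin{enumerate}[a)]
\item A {\em quantum representation} of $D$, with accuracy $\varepsilon$ and cost $L$,
consists of a number $\kappa\in(0,L]$ and two circuits of at most $L$ gates, which may
include controlled calls to $U_0,U_1,\overline U_0,\overline U_1$. For all preparations
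$U_0,U_1$, the output states $\tau_\pm$ of the circuits must satisfy
\begin{align}\label{eq:rep}
\bigl|D(\rho_0,\rho_1)-\kappa\bigl(S(\tau_+)-S(\tau_-)\bigr)\bigr|\le\varepsilon .
\end{align}
\item A {\em classical representation} consists of $\kappa\in(0,L]$ and two randomized
algorithms. Each evaluates $\mathsf C_0,\mathsf C_1$ at no more than $L$ adaptively
chosen points, and outputs at most $L$ bits. For all samplers $\mathsf C_0,\mathsf C_1$,
with distributions $P,Q$, the outputs $Y_\pm$ must satisfy
\begin{align}
\bigl|D(P,Q)-\kappa\bigl(H(Y_+)-H(Y_-)\bigr)\bigr|\le\varepsilon .
\end{align}
\end{enumerate}
\end{definition}

The algorithms in b) have unlimited running time. They choose the inputs of the samplers
and may process them in any way, for instance by hashing.

\begin{remark}\label{rem:combine}
As in \cite{HL26}, a linear combination $\sum_iw_iS(\tau_i)$ is a single entropy
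difference. Take $\kappa\ge\sum_i|w_i|$. To generate $\tau_\pm$, draw the index $i$ with
probability $|w_i|/\kappa$, and a dummy index with the remaining probability. Output the
index together with $\tau_i$ if $\pm w_i>0$, and together with a fixed pure state otherwise.
Then
\begin{align}
\kappa\bigl(S(\tau_+)-S(\tau_-)\bigr)=\sum_iw_iS(\tau_i).
\end{align}
An additive constant is a multiple of the entropy of a fair bit. The same construction
applies to Shannon entropies.
\end{remark}

\begin{remark}\label{rem:round}
Moving a state of $L$ qubits by $\eta$ in trace distance changes its entropy by at most
$\eta L\log2+h(\eta)$ (the Fannes--Audenaert inequality). We may therefore round
probabilities, and approximate gates over a fixed universal set by the Solovay--Kitaev
theorem, with polynomial overhead and exponentially small error.
\end{remark}

\subsection{Statistical Zero Knowledge}

An instance of $\SD_{\alpha,\beta}$ or $\QSD_{\alpha,\beta}$ is a pair of circuits with a
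description of length $n$. It is a yes instance if $T\ge\alpha(n)$ and a no instance if
$T\le\beta(n)$. We call the thresholds {\em admissible} if they are rational, computable
in time $\poly(n)$, and satisfy $0<\beta<\alpha<1$ and $\alpha-\beta\ge1/\poly(n)$.
Relative to an oracle, the circuits may contain oracle gates. Only the following facts
about $\SZK$ and $\QSZK$ are needed.

\begin{proposition}\label{prop:known}
\begin{enumerate}[a)]
\item \cite{GV99,GSV98} A promise problem is in $\SZK$ if and only if there are two
randomized polynomial-time algorithms whose outputs satisfy $H(Y_+)-H(Y_-)\ge1$ on yes
instances and $H(Y_+)-H(Y_-)\le-1$ on no instances. The proofs are black-box, so this
holds relative to every oracle.
\item \cite{BST10,Wat09} Given circuits that prepare $\tau_\pm$, the problem of deciding
whether $S(\tau_+)-S(\tau_-)$ is at least $1$ or at most $-1$ is in $\QSZK$.
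\item \cite{Wat02} For every problem in $\QSZK$, a polynomial-time algorithm maps an
instance and $1^k$ to circuits for two states whose trace distance is at least $1-2^{-k}$
on yes instances and at most $2^{-k}$ on no instances.
\end{enumerate}
\end{proposition}

\section{Representation by von Neumann Entropies}\label{sec:quantum}

The trace distance is the integral, over $s>0$, of the number of eigenvalues of
$\rho_0-\rho_1$ that exceed $s$. We count these eigenvalues with a Hermitian matrix that
is affine in the amplitudes \eqref{eq:prep}, and whose entries can therefore serve as the
amplitudes of a new state. Fewer than $1/s$ eigenvalues exceed $s$. This allows the matrix
to be compressed to a dimension only polynomially larger than $1/s$, where it suffices to
know its spectral distribution to inverse-polynomial accuracy.

\subsection{Basic Tool}

Fix a nondecreasing, piecewise polynomial, $C^5$ function $\chi$ with rational coefficients,
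equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $\delta\in(0,\frac12]$, let
$g(t)=\chi(t/\delta)$. For a matrix $X=[X_0\;X_1]$ whose blocks have $b_0$ and $b_1$
columns, define
\begin{align}\label{eq:M}
\cM(X)=\begin{pmatrix}-I&X_0&X_1\\X_0^*&-I&0\\X_1^*&0&I\end{pmatrix},
\qquad \Gamma(X)=\tr g\bigl(\cM(X)\bigr)-b_1 .
\end{align}
This is an instance of the linearization used in random matrix theory (see, e.g.,
\cite{HT05}).

\begin{lemma}\label{lem:count}
\begin{enumerate}[a)]
\item For $s>0$,
\begin{align}\label{eq:count}
\Gamma(X/\sqrt s)=\int_0^\delta g'(t)\,\iota(A_t-sI)\,\dd t,\qquad
A_t\triangleq\frac{X_0X_0^*}{(1+t)^2}-\frac{X_1X_1^*}{1-t^2}.
\end{align}
\item $\Gamma(X)$ is determined by the pair $(X_0X_0^*,X_1X_1^*)$. For given $b_0,b_1$, it
is also determined by $X^*X$.
\item If the blocks of $X$ and $X'$ have the same sizes, then
\begin{align}\label{eq:stable}
|\Gamma(X)-\Gamma(X')|\le\frac C\delta\,\|X-X'\|_4\,
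\bigl(\|X\|_2^2+\|X'\|_2^2\bigr)^{3/4}.
\end{align}
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
a) By scaling, take $s=1$. We have $\tr g(\cM)=\int_0^\delta g'(t)\,\iota(\cM-tI)\,\dd t$.
The lower right $2\times2$ block of $\cM-tI$ is invertible and has $b_1$ positive
eigenvalues. Its Schur complement is
\begin{align}
-(1+t)I+\frac{X_0X_0^*}{1+t}-\frac{X_1X_1^*}{1-t}=(1+t)(A_t-I).
\end{align}
Sylvester's law of inertia gives $\iota(\cM-tI)=b_1+\iota(A_t-I)$, and
\eqref{eq:count} follows because $g'$ integrates to $1$.

b) The first claim is immediate from \eqref{eq:count}. For the second, $A_t=XJ_tX^*$
with a diagonal matrix $J_t$ that does not depend on $X$. Hence $A_t$ and $J_tX^*X$ have
the same nonzero eigenvalues.

c) We use Mirsky's inequality \cite[Chapters~III and~IV]{Bhatia}: the $\ell_p$ distance
between the ordered eigenvalue sequences of two Hermitian matrices is at most the
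Schatten $p$-norm of their difference. Let $\lambda_i,\lambda_i',\lambda_i^0$ be the ordered
eigenvalues of $\cM(X),\cM(X'),\cM(0)$. Then $\lambda_i^0=\pm1$ and
\begin{align}\label{eq:mirsky}
\sum_i|\lambda_i-\lambda_i^0|^2\le2\|X\|_2^2,\quad
\sum_i|\lambda_i'-\lambda_i^0|^2\le2\|X'\|_2^2,\quad
\sum_i|\lambda_i-\lambda_i'|^4\le2\|X-X'\|_4^4 .
\end{align}
If $\lambda_i$ and $\lambda_i'$ are both within $\frac12$ of $\lambda_i^0$, then
$g(\lambda_i)=g(\lambda_i')$. By \eqref{eq:mirsky}, there are at most
$8(\|X\|_2^2+\|X'\|_2^2)$ other indices. On these, use
$|g(\lambda_i)-g(\lambda_i')|\le C|\lambda_i-\lambda_i'|/\delta$ and H\"older's inequality.
\end{IEEEproof}

\subsection{Dimension Reduction}

We compress with the count sketch of \cite{CCF04}. Let $d=2^k$. A seed
$\sigma=(\varphi,\xi,u)$ has three independent parts:
\begin{itemize}
\item a uniformly random $\mathbb F_2$-linear map $\varphi\colon\{0,1\}^n\to\{0,1\}^k$;
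\item $4$-wise independent uniform signs $\xi(r)$, $r\in\{0,1\}^n$, obtained from one bit
of a random polynomial of degree at most $3$ over $\mathbb F_{2^n}$;
\item a uniformly random $u\in\{0,1\}^n$.
\end{itemize}
The seed is a uniform string of $nk+5n$ bits. It defines the real $2^n\times d$ matrix
\begin{align}
R_\sigma(r,j)=\xi(r)\,(-1)^{u\cdot r}\,1\{\varphi(r)=j\}.
\end{align}
Let $X_0,X_1$ be the amplitude matrices of two preparations, and $X=[X_0\;X_1]$. Let
$\omega=(\sigma',\sigma)$ be uniform on the set $\Omega$ of pairs of seeds, and put
\begin{align}
\widehat X_\omega=\bigl[R_{\sigma'}^{\top}X_0R_\sigma\;\;\;R_{\sigma'}^{\top}X_1R_\sigma\bigr].
\end{align}

\begin{lemma}\label{lem:sketch}
Each of the two blocks of $\widehat X_\omega$ has expected squared Frobenius norm $1$.
Furthermore, for all $s>0$,
\begin{align}\label{eq:sketch}
s\;\E\bigl|\Gamma(\widehat X_\omega/\sqrt s)-\Gamma(X/\sqrt s)\bigr|
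\le\frac{C}{\delta\,(sd)^{1/4}} .
\end{align}
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:sketch}.
\end{IEEEproof}

\subsection{Entropy and the Spectral Distribution}

Fix $s$ and $d$ with $sd\ge2$, and write $\cM_\omega=\cM(\widehat X_\omega/\sqrt s)$, a
matrix of order $3d$. Let $\mu$ be the distribution of a uniformly chosen eigenvalue of
$\cM_\omega$, with $\omega$ uniform. From \eqref{eq:M} and Lemma~\ref{lem:sketch},
\begin{align}\label{eq:moments}
\int x\,\dd\mu=-\frac13,\qquad\int x^2\,\dd\mu=1+\frac4{3sd}\le2 .
\end{align}
For $z\in\mathbb C$, define
\begin{align}
v(z)&=\int|x-z|^2\,\dd\mu(x)=1+\frac4{3sd}+\frac23\operatorname{Re}z+|z|^2>0,\\
\Lambda(z)&=\int|x-z|^2\log|x-z|^2\,\dd\mu(x).
\end{align}
Note that $v(z)$ does not depend on the states. Consider the unit vector
\begin{align}\label{eq:Psi}
\ket{\Psi_z}=\frac1{\sqrt{3d\,|\Omega|\,v(z)}}\sum_{\omega\in\Omega}\;\sum_{i,j=1}^{3d}
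(\cM_\omega-zI)_{ij}\,\ket{\omega,i}\ket{\omega,j},
\end{align}
and let $\tau_z$ be its marginal on the first factor.

\begin{lemma}\label{lem:entropy}
\begin{enumerate}[a)]
\item The entropy of $\tau_z$ satisfies
\begin{align}\label{eq:LS}
\Lambda(z)=v(z)\Bigl(\log\bigl(3d\,|\Omega|\,v(z)\bigr)-S(\tau_z)\Bigr).
\end{align}
\item For every compactly supported $C^4$ function $G\colon\mathbb C\to\mathbb R$,
\begin{align}\label{eq:inversion}
\int G\,\dd\mu=\frac1{16\pi}\int_{\mathbb C}\nabla^4G(z)\,\Lambda(z)\,\dd^2z,
\end{align}
where $\nabla^4$ is the square of the planar Laplacian.
\item $\ket{\Psi_z}$ can be prepared with $\poly(n,\log d)$ gates and a bounded number of
controlled calls to $U_0,U_1,\overline U_0,\overline U_1$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
a) The state $\tau_z$ is proportional to
$\bigoplus_\omega(\cM_\omega-zI)(\cM_\omega-zI)^*$. Since $\cM_\omega$ is Hermitian, the
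eigenvalues of $\tau_z$ are $|\lambda-z|^2/(3d|\Omega|v(z))$, where $\lambda$ runs over the
eigenvalues of all the $\cM_\omega$. This gives \eqref{eq:LS}.

b) The Laplacian of $|z|^2\log|z|^2$ is $8\log|z|+8$, and the Laplacian of $\log|z|$ is
$2\pi$ times the unit mass at $0$. Therefore
\begin{align}
G(x)=\frac1{16\pi}\int_{\mathbb C}\nabla^4G(z)\,|x-z|^2\log|x-z|^2\,\dd^2z .
\end{align}
Now average over $x\sim\mu$.

c) First consider the isometry
\begin{align}\label{eq:V}
V\ket r=|\Omega|^{-1/4}\sum_\sigma\sum_jR_\sigma(r,j)\ket\sigma\ket j .
\end{align}
To implement it, create a uniform superposition of $(\varphi,\xi)$, write $\varphi(r)$
into a new register, and apply the sign $\xi(r)$, uncomputing all work bits. Then apply
Hadamard gates to the register holding $r$. This last step produces
$2^{-n/2}\sum_u(-1)^{u\cdot r}\ket u$, so that register becomes the part $u$ of the seed.

Apply $V\otimes V$ to $U_b\ket0$ and copy the seeds in the computational basis. The result is
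\begin{align}\label{eq:block}
|\Omega|^{-1/2}\sum_\omega\sum_{i,j=1}^d(B_\omega)_{ij}\ket{\omega,i}\ket{\omega,j}
\end{align}
with $B_\omega=R_{\sigma'}^\top X_bR_\sigma$. Since the sketches are real, using
$\overline U_b$ and exchanging the registers $i$ and $j$ gives \eqref{eq:block} with
$B_\omega^*$ in place of $B_\omega$. Hadamard and controlled-NOT gates give
\eqref{eq:block} with $B_\omega=I/\sqrt d$. None of these circuits leaves any other
register in use.

Each index in \eqref{eq:Psi} consists of a block label in $\{1,2,3\}$ and a position in the
block. Prepare the two block labels with amplitudes
\begin{align}
\frac1{\sqrt{3d\,v(z)}}
\begin{pmatrix}-\sqrt d\,(1+z)&s^{-1/2}&s^{-1/2}\\
s^{-1/2}&-\sqrt d\,(1+z)&0\\ s^{-1/2}&0&\sqrt d\,(1-z)\end{pmatrix},
\end{align}
and, controlled on them, prepare the corresponding vector \eqref{eq:block}. This yields
\eqref{eq:Psi}.
\end{IEEEproof}

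\begin{remark}
Identity \eqref{eq:inversion} is analogous to Girko's recovery of a spectral distribution
from log-determinants \cite{Girko}. Entropy plays for $\nabla^4$ the role that the
log-determinant plays for the Laplacian.
\end{remark}

\subsection{Trace Distance}

\begin{theorem}\label{thm:main}
For all $n$ and $\varepsilon\in(0,1)$, the trace distance between $n$-qubit states has a
quantum representation with accuracy $\varepsilon$ and cost $\poly(n/\varepsilon)$. The
number $\kappa$ and the two circuits can be computed in time $\poly(n/\varepsilon)$.
\end{theorem}

\begin{IEEEproof}
Let $\delta=1/\lceil8/\varepsilon\rceil$ and $s_j=(1+\delta)^{-j}$. Let $J$ be the least
integer with $s_J\le\delta2^{-n}$, so that $J=\poly(n/\varepsilon)$.

{\em Step 1: summation over scales.} By \eqref{eq:count},
\begin{align}
I_0\triangleq\int_0^\infty\Gamma(X/\sqrt s)\,\dd s=\int_0^\delta g'(t)\tr(A_t)_+\,\dd t .
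\end{align}
Here $A_0=\rho_0-\rho_1$, and $\|A_t-A_0\|_1\le3t$ for $t\le\frac12$. Thus
$|I_0-T|\le3\delta$. Since $A_t\le\rho_0$, we have $I_0\le1$, and $\Gamma(X/\sqrt s)$
vanishes for $s\ge1$. Moreover, $\Gamma(X/\sqrt s)$ is nonincreasing in $s$ and lies in
$[0,2^n]$. From $\delta s_j=s_{j-1}-s_j=(1+\delta)(s_j-s_{j+1})$ we get
\begin{align}
I_0-2^ns_J\le\delta\sum_{j=1}^Js_j\,\Gamma(X/\sqrt{s_j})\le(1+\delta)I_0,
\end{align}
and consequently
\begin{align}\label{eq:step1}
\Bigl|T-\delta\sum_{j=1}^Js_j\,\Gamma(X/\sqrt{s_j})\Bigr|\le4\delta .
\end{align}

{\em Step 2: compression and truncation.} Let $K\ge2$ be an integer, and let $d_j$ be the
power of $2$ with $K\le s_jd_j<2K$. A subscript $j$ will indicate the choice
$(s,d)=(s_j,d_j)$. With this choice,
\begin{align}\label{eq:EG}
\E\,\Gamma(\widehat X_\omega/\sqrt{s_j})=d_j\Bigl(3\int g\,\dd\mu_j-1\Bigr).
\end{align}
Define
\begin{align}
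G(x+\mathrm iy)=g(x)\,\chi(2-x/K)\,\chi(2-|y|).
\end{align}
This $C^5$ function is supported in $\mathcal R=[0,2K]\times[-2,2]$, and its derivatives up
to order $5$ are at most $C\delta^{-5}$ in modulus. It equals $g$ on $(-\infty,K]$, so
$\int|G-g|\,\dd\mu_j\le2/K^2$ by \eqref{eq:moments}. Hence
\begin{align}\label{eq:step2}
\Bigl|T-\delta\sum_{j=1}^Js_jd_j\Bigl(3\int G\,\dd\mu_j-1\Bigr)\Bigr|
&\le4\delta+\frac{CJ}{K^{1/4}}+\frac{12\delta J}K\\
&\le6\delta,\label{eq:step2b}
\end{align}
where \eqref{eq:step2} follows from \eqref{eq:step1}, \eqref{eq:sketch} and \eqref{eq:EG},
and \eqref{eq:step2b} holds by choosing $K$ to be a large constant multiple of
$(J/\delta)^4$. The dimensions $d_j$ may be exponentially large, but $s_jd_j$, $\log d_j$
and $\log|\Omega_j|$ are all $\poly(n/\varepsilon)$.

{\em Step 3: inversion.} Since $0\le S(\tau_z)\le\log(3d|\Omega|)$, identity
\eqref{eq:LS} shows that $|\Lambda_j|\le\poly(n/\varepsilon)$ on $\mathcal R$. The gradient of
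$|z|^2\log|z|^2$ is at most $C(1+|z|^2)$ in modulus, so $|\nabla\Lambda_j|\le CK^2$ on
$\mathcal R$ by \eqref{eq:moments}. The integrand in \eqref{eq:inversion} therefore has a
Lipschitz constant $\poly(n/\varepsilon)$, uniformly over the states. Replace the integral
by a Riemann sum on a grid of $\poly(n/\varepsilon)$ points in $\mathcal R$, chosen so that
each $\int G\,\dd\mu_j$ changes by at most $1/(6JK)$. This adds at most $\delta$ to
\eqref{eq:step2b}. Substituting \eqref{eq:LS}, we arrive at
\begin{align}
\Bigl|T-w_0-\sum_{j,z}w_{j,z}\,S(\tau_{j,z})\Bigr|\le7\delta .
\end{align}
The number of terms and the moduli of the weights are $\poly(n/\varepsilon)$. The weights
are explicit, do not depend on the states, and can be computed to exponentially small error
in polynomial time. Lemma~\ref{lem:entropy}c) and Remarks~\ref{rem:combine}
and~\ref{rem:round} now give \eqref{eq:rep} with error at most $8\delta\le\varepsilon$.
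\end{IEEEproof}

\subsection{Other Divergences}

\begin{corollary}\label{cor:f}
The following have quantum representations with accuracy $\varepsilon$:
\begin{enumerate}[a)]
\item the fidelity $\|\sqrt{\rho_0}\sqrt{\rho_1}\|_1$, with cost $\poly(n/\varepsilon)$;
\item $E_\gamma$, with cost $\poly(n\gamma/\varepsilon)$;
\item $D_f$, with cost $\poly(n/\varepsilon)$, for every fixed $f$ such that $f$ and
$f^\star$ are finite and H\"older continuous at $0$.
\end{enumerate}
\end{corollary}

\begin{IEEEproof}
a) From the vectors $(\ket0\otimes U_0\ket0\pm\ket1\otimes U_1\ket0)/\sqrt2$, trace out the
$n$ qubits that carry $\rho_0$ and $\rho_1$. The difference of the two resulting states has
zero diagonal blocks and off-diagonal block $X_0^\top\overline X_1$. Their trace distance is
thus $\|X_0^*X_1\|_1$, which is the fidelity.

b) With $p=1/(1+\gamma)$, the trace distance between $p\rho_0\oplus(1-p)\oplus0$ and
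$(1-p)\rho_1\oplus0\oplus p$ equals $pE_\gamma(\rho_0\|\rho_1)+1-p$.

c) By convexity, for $\gamma>1$,
\begin{align}
f''\bigl((\gamma,\infty)\bigr)=f^\star(0)-f_+'(\gamma)
\le f^\star(0)-\frac{\gamma}{\gamma-1}f^\star(1/\gamma),
\end{align}
which is $O(\gamma^{-c})$ as $\gamma\to\infty$. The same holds for $(f^\star)''$. Both
measures in \eqref{eq:int} are therefore finite, and can be restricted to
$\gamma\le\poly(1/\varepsilon)$ with error $\varepsilon/3$. Since $E_\gamma$ is monotone in
$\gamma$ with values in $[0,1]$, replacing each measure by equal masses at
$O(1/\varepsilon)$ of its quantiles adds at most $\varepsilon/3$. Apply b) at these points,
followed by Remark~\ref{rem:combine}.
\end{IEEEproof}

\section{Representation by Shannon Entropies}\label{sec:classical}

Theorem~\ref{thm:main} applies in particular to probability measures, but it passes through
states that are not classical. This section shows that this is unavoidable.

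\subsection{Basic Tool}

\begin{definition}\label{def:ensemble}
Let $M=2^b$, and let $\mu$ be a probability measure on $[-1,1]$. Draw
$\theta_1,\dots,\theta_M$ independently from $\mu$. Then, independently for each
$u\in\{0,1\}^{2b}$, draw a uniform label $\ell(u)\in\{1,\dots,M\}$ and a sign $a(u)$ with
mean $\theta_{\ell(u)}$. The {\em random table} $O=(\ell(u),a(u))_u$ defines the samplers
\begin{align}\label{eq:samplers}
\mathsf C_0(u)=\bigl(\ell(u),a(u)\bigr),\qquad\mathsf C_1(u)=\bigl(\ell(u),-a(u)\bigr).
\end{align}
\end{definition}

The distributions $P,Q$ of these samplers satisfy $T(P,Q)=\sum_i|V_i|$, where
$V_i=M^{-2}\sum_ua(u)1\{\ell(u)=i\}$. Given $\theta_i$, the mean of $V_i$ is $\theta_i/M$
and its variance is at most $M^{-3}$. Also, $M^{-1}\sum_i|\theta_i|$ has variance at most
$1/M$. Hence
\begin{align}\label{eq:conc}
\E\Bigl|T(P,Q)-\int|\theta|\,\dd\mu\Bigr|\le\frac2{\sqrt M}.
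\end{align}

If $Y$ is the output of a randomized algorithm with access to $O$, let $H_\mu(Y|O)$ denote
the conditional entropy. It is the entropy of the output for a fixed table, averaged over
the table.

\begin{theorem}\label{thm:tool}
Suppose that an algorithm reads at most $L$ entries of $O$, adaptively, and outputs a string
$Y$ of at most $L$ bits. If $\mu_0$ and $\mu_1$ have the same mean, then
\begin{align}\label{eq:tool}
\bigl|H_{\mu_1}(Y|O)-H_{\mu_0}(Y|O)\bigr|
\le2L\,\sup_{j\ge2}\Bigl|\int\theta^j\,\dd(\mu_1-\mu_0)\Bigr|+\frac{2L(L+3)}{\sqrt M}.
\end{align}
\end{theorem}

\begin{IEEEproof}
Denote the supremum in \eqref{eq:tool} by $\eta$. We may assume that no entry is read twice.

{\em Step 1: removing collisions.} Modify the algorithm so that it stops with a special
symbol as soon as it sees a label for the second time, and call the new output $Y'$. The
label of a new entry is uniform and independent of everything read before. Thus
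$\mathbb P[Y'\ne Y]\le L^2/M$. Both outputs lie in a set of size $2^{L+1}$, so Fano's
inequality and $h(p)\le2\sqrt p$ give, for every $\mu$,
\begin{align}\label{eq:fano}
\bigl|H_\mu(Y|O)-H_\mu(Y'|O)\bigr|\le\max\{H(Y|Y'),H(Y'|Y)\}\le\frac{L(L+3)}{\sqrt M}.
\end{align}

{\em Step 2: one label at a time.} Change the laws of $\theta_1,\dots,\theta_M$ from $\mu_0$
to $\mu_1$ successively. It suffices to show that the $i$th change moves $H(Y'|O)$ by at
most $2L\eta/M$. Let $\mathcal U=\{u:\ell(u)=i\}$. Condition on the data $\mathcal D$
consisting of all the labels and all the signs outside $\mathcal U$. These data are
independent of $\theta_i$. Let $w$ be the probability, over its own coins, that the modified
algorithm reads an entry in $\mathcal U$. Then $w$ is a function of $\mathcal D$, and
$\E w\le L/M$.

For fixed coins, the first entry $u\in\mathcal U$ to be read, if any, is determined by
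$\mathcal D$. Reading a second one stops the algorithm, so the output depends on the signs in
$\mathcal U$ only through $a(u)$. Averaging over the coins,
\begin{align}\label{eq:additive}
p_y\triangleq\mathbb P[Y'=y\,|\,O]=b_y+\sum_{u\in\mathcal U}c_{y,u}\bigl(a(u)\bigr),
\end{align}
where the nonnegative numbers $b_y$ and $c_{y,u}(\pm1)$ depend only on $\mathcal D$, and
\begin{align}\label{eq:my}
m_y\triangleq\frac12\sum_{u\in\mathcal U}\bigl(c_{y,u}(1)+c_{y,u}(-1)\bigr)
\quad\text{satisfies}\quad\sum_ym_y=w .
\end{align}

{\em Step 3: the entropy as a polynomial.} Let $\E_\theta$ denote expectation given
$\mathcal D$ and $\theta_i=\theta$, under which the signs in $\mathcal U$ are independent
with mean $\theta$. Each such expectation is a polynomial in $\theta$. For
$\phi(\theta)=\sum_j\phi_j\theta^j$, define the seminorm $\|\phi\|_*=\sum_{j\ge2}|\phi_j|$.
By \eqref{eq:additive}, for $s>0$,
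\begin{align}\label{eq:laplace}
\E_\theta\,e^{-sp_y}=e^{-sb_y}\prod_{u\in\mathcal U}(A_u+\theta B_u),
\qquad A_u\pm B_u=e^{-s\,c_{y,u}(\pm1)} .
\end{align}
Here $|A_u|+|B_u|\le1$ and $\sum_u|B_u|\le sm_y$. Every term of degree at least $2$ in the
expansion of \eqref{eq:laplace} contains a factor $B_uB_{u'}$ with $u\ne u'$. Therefore
\begin{align}\label{eq:minbound}
\bigl\|\E_\theta\,e^{-sp_y}\bigr\|_*\le\min\{1,s^2m_y^2\}.
\end{align}
We now use the identity
\begin{align}\label{eq:xlogx}
x\log x=\int_0^\infty\bigl(e^{-sx}-1+x(1-e^{-s})\bigr)\frac{\dd s}{s^2},\qquad x\ge0,
\end{align}
whose two sides vanish at $0$ and $1$ and have second derivative $1/x$. The polynomial
$\Phi(\theta)=-\E_\theta\sum_yp_y\log p_y$ satisfies
\begin{align}
\|\Phi\|_*&\le\sum_y\int_0^\infty\min\{1,s^2m_y^2\}\frac{\dd s}{s^2}\label{eq:Phi1}\\
&=2\sum_ym_y=2w,\label{eq:Phi2}
\end{align}
where \eqref{eq:Phi1} follows from \eqref{eq:minbound} and \eqref{eq:xlogx}, since
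$\E_\theta\,p_y$ is affine in $\theta$; and \eqref{eq:Phi2} uses \eqref{eq:my}. As $\mu_0$
and $\mu_1$ have the same mean, $|\int\Phi\,\dd(\mu_1-\mu_0)|\le2w\eta$. Averaging over
$\mathcal D$ gives the bound $2L\eta/M$. Summing over $i$ and using \eqref{eq:fano} twice
proves \eqref{eq:tool}.
\end{IEEEproof}

\begin{remark}
Priors with matching moments are a standard device for lower bounds in the estimation of
nonsmooth functionals \cite{LNS99,CL11}, where they make the laws of the observations
close. That would not suffice here. Conditioning on $O$ allows the entropy to detect
properties of the table that no small number of queries reveals.
\end{remark}

\subsection{Total Variation Distance and Moments of the Posterior Bias}

Let $B$ be a uniform sign. Let $Z\sim P$ if $B=1$ and $Z\sim Q$ if $B=-1$, and put
\begin{align}
\Theta=\E[B|Z]=\frac{P(Z)-Q(Z)}{P(Z)+Q(Z)} .
\end{align}
Then $T=\E|\Theta|$. The even moments $\E\,\Theta^{2j}$ are $f$-divergences; up to a factor
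of $2$, they are Tops\o e's triangular discriminations of order $j$ \cite{Top00}. The next
result extends the familiar inequality $T^2\le\E\,\Theta^2\le T$, and shows that the degree
of the extension has the best possible order.

\begin{theorem}\label{thm:ineq}
\begin{enumerate}[a)]
\item For every integer $k\ge1$ there is an explicit even polynomial $p_k$ of degree
$16k+2$, with rational coefficients of modulus $2^{O(k)}$, such that for all $P,Q$
\begin{align}\label{eq:ineq}
\frac{kT^2}{1+(k-1)T}\le\E\,p_k(\Theta)\le T .
\end{align}
\item Let $0<\beta<\alpha<1$, and let $m$ be a positive integer with
$25m\,\Pi(\alpha,\beta)\le1$. There are symmetric probability measures $\mu_0,\mu_1$ on
$[-1,1]$, with equal moments up to order $m$, such that
\begin{align}\label{eq:priors}
\int|\theta|\,\dd\mu_0=\beta,\qquad\int|\theta|\,\dd\mu_1\ge\alpha,\qquad
\sup_j\Bigl|\int\theta^j\,\dd(\mu_1-\mu_0)\Bigr|\le2^{-m}.
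\end{align}
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:ineq}.
\end{IEEEproof}

Moments can in turn be extracted from entropies. This was done for the second moment in
\cite{BDRV19}, and by interpolation for higher moments in \cite{HL26}. We need the
following form, in which the degree and the accuracy are separate parameters.

\begin{lemma}\label{lem:interp}
If $p$ is an even polynomial of degree at most $m$ with coefficients of modulus $2^{O(m)}$,
then $\E\,p(\Theta)$ has a classical representation with accuracy $\varepsilon$ and cost
$n(2^m/\varepsilon)^{O(1)}$. Given $p$, its algorithms can be constructed and run in time
polynomial in this cost.
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:interp}.
\end{IEEEproof}

\subsection{The Cost of the Total Variation Distance}

\begin{theorem}\label{thm:cost}
There is $c>0$ such that, for $\varepsilon\le c$ and $n\ge1/c$, the least cost $L$ of a
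classical representation of $T$ with accuracy $\varepsilon$ satisfies
\begin{align}
2^{\,c\min\{1/\varepsilon,\;n\}}\le L\le n\,2^{O(1/\varepsilon)} .
\end{align}
In particular, $L=2^{\Theta(1/\varepsilon)}$ for $1/n\le\varepsilon\le1/\log n$.
\end{theorem}

\begin{IEEEproof}
The upper bound is due to \cite{HL26}. It also follows from Lemma~\ref{lem:interp}, since the
left side of \eqref{eq:ineq} is at least $T-1/k$.

For the lower bound we may assume $\varepsilon\ge1/n$, because increasing $\varepsilon$
cannot increase the least cost. Take $\beta=\frac12$ and $\alpha=\frac12+4\varepsilon$, so
that $\Pi\le16\varepsilon$ for small $\varepsilon$. Apply Theorem~\ref{thm:ineq}b) with
$m=\lfloor1/(400\varepsilon)\rfloor$, and average the representation over the random tables
with $b=\lfloor n/2\rfloor$. By \eqref{eq:conc}, \eqref{eq:tool} and \eqref{eq:priors},
\begin{align}
4\varepsilon\le2\varepsilon+\frac4{\sqrt M}
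+2L\Bigl(2L\,2^{-m}+\frac{2L(L+3)}{\sqrt M}\Bigr).
\end{align}
Thus $\varepsilon\le CL^3(2^{-m}+2^{-n/4})$. Since $n\ge1/\varepsilon$, the claim follows.
\end{IEEEproof}

\subsection{Polynomial Cost Requires Analyticity}

\begin{theorem}\label{thm:analytic}
Let $f(0)$ and $f^\star(0)$ be finite. If $D_f$ has classical representations with accuracy
$\varepsilon$ and cost $\poly(n/\varepsilon)$ for all $n$ and $\varepsilon$, then
$f+f^\star$ is real analytic on $(0,\infty)$.
\end{theorem}

\begin{IEEEproof}
The function
\begin{align}
F(\theta)=\frac{1-\theta}2\,(f+f^\star)\Bigl(\frac{1+\theta}{1-\theta}\Bigr)
\end{align}
is convex and extends continuously to $[-1,1]$. It is enough to show that it is analytic on
$[-r,r]$ for each $r<1$. Constants below may depend on $f$ and $r$.

For the samplers \eqref{eq:samplers}, let $N_i$ be the number of entries with label $i$, and
let $\hat\theta_i$ be the average of their signs. Then
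$D_f(P\|Q)=M^{-2}\sum_iN_iF(\hat\theta_i)$. By convexity and boundedness,
$|F(x)-F(\theta)|\le C|x-\theta|$ for $|x|\le1$ and $|\theta|\le r$. Hence, if $\mu$ is
supported in $[-r,r]$,
\begin{align}\label{eq:EDf}
\Bigl|\E\,D_f(P\|Q)-\int F\,\dd\mu\Bigr|\le\frac C{M^2}\sum_i\E\sqrt{N_i}\le\frac C{\sqrt M}.
\end{align}
Let $e_m$ be the error of best uniform approximation of $F$ on $[-r,r]$ by polynomials of
degree $m\ge1$. By the Hahn--Banach theorem, there are probability measures $\mu_0,\mu_1$
on $[-r,r]$ with equal moments up to order $m$ and $\int F\,\dd(\mu_1-\mu_0)=2e_m$. All
their moments differ by at most $2r^m$. Take $b=m$, $n=2m$ and $\varepsilon=e^{-cm}$.
Theorem~\ref{thm:tool} and \eqref{eq:EDf} give
\begin{align}
e_m\le e^{-cm}+CL^3\bigl(r^m+2^{-m/2}\bigr),\qquad L=\poly(me^{cm}).
\end{align}
For small $c$, the right side decays exponentially in $m$. By Bernstein's theorem
\cite[Chapter~7]{DL93}, exponential decay of $e_m$ implies that $F$ is analytic on $[-r,r]$.
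\end{IEEEproof}

\begin{example}
For the $E_\gamma$ divergence, $f+f^\star$ has a corner at $\gamma$. For Marton's divergence
(see \cite[Section~II-B]{SV16}), it equals $(t-1)^2/\max\{1,t\}$, which is twice
differentiable but not analytic at $1$. Neither divergence has classical representations of
polynomial cost. By Corollary~\ref{cor:f}, both have quantum ones.
\end{example}

\section{Polarization}\label{sec:polar}

\subsection{Quantum States}

\begin{theorem}\label{thm:qszk}
Let $\alpha,\beta$ be admissible.
\begin{enumerate}[a)]
\item $\QSD_{\alpha,\beta}\in\QSZK$. The problem is $\QSZK$-complete if, in addition,
$\min\{\beta,1-\alpha\}\ge1/\poly(n)$.
\item A polynomial-time algorithm maps circuits for $\rho_0,\rho_1$, together with $1^k$, to
circuits for states $\rho_0',\rho_1'$ such that
\begin{align}
T(\rho_0,\rho_1)\ge\alpha\;&\Longrightarrow\;T(\rho_0',\rho_1')\ge1-2^{-k},\\
T(\rho_0,\rho_1)\le\beta\;&\Longrightarrow\;T(\rho_0',\rho_1')\le2^{-k}.
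\end{align}
\end{enumerate}
\end{theorem}

\begin{IEEEproof}
Pad the circuits with idle qubits to bring them to the form \eqref{eq:prep}, and let
$\varepsilon=(\alpha-\beta)/4$. Theorem~\ref{thm:main} and Remark~\ref{rem:combine} produce,
in polynomial time, a representation of $T-\frac12(\alpha+\beta)$ with accuracy
$\varepsilon$. Then $S(\tau_+)-S(\tau_-)$ is at least $\varepsilon/\kappa$ on yes instances
and at most $-\varepsilon/\kappa$ on no instances. Taking
$\lceil\kappa/\varepsilon\rceil$ copies of each state gives an instance of the problem in
Proposition~\ref{prop:known}b). This proves the containment. Completeness and Part~b) follow
from Proposition~\ref{prop:known}c).
\end{IEEEproof}

By \cite[Theorem~1.1]{HL26}, $\QSD$ with an inverse-polynomial gap is complete for
$\mathsf{QIP}_{\rm bit}$, defined with an inverse-polynomial gap between completeness and
soundness. We obtain the following.

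\begin{corollary}
$\mathsf{QIP}_{\rm bit}=\QSZK$.
\end{corollary}

\subsection{Probability Measures}

\begin{theorem}\label{thm:szk}
Let $\alpha,\beta$ be admissible. Then $\SD_{\alpha,\beta}\in\SZK$ relative to every oracle
if and only if
\begin{align}\label{eq:cond}
\liminf_{n\to\infty}\;\Pi\bigl(\alpha(n),\beta(n)\bigr)\,\log n>0 .
\end{align}
\end{theorem}

\begin{IEEEproof}
{\em Sufficiency.} Let $k=\lceil2/\Pi\rceil=O(\log n)$. By \eqref{eq:ineq},
$\E\,p_k(\Theta)\le\beta$ on no instances. On yes instances,
\begin{align}
\E\,p_k(\Theta)-\beta&\ge\frac{k\alpha(\alpha-\beta)-\beta(1-\alpha)}{1+(k-1)\alpha}
\label{eq:gap1}\\
&\ge\tfrac12\,\alpha(\alpha-\beta),\label{eq:gap2}
\end{align}
where \eqref{eq:gap1} holds since the left side of \eqref{eq:ineq} increases with $T$, and
\eqref{eq:gap2} follows from $k\Pi\ge2$. This gap is at least $1/\poly(n)$. Apply
Lemma~\ref{lem:interp}, subtract the midpoint of the gap and take independent copies, as in
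the proof of Theorem~\ref{thm:qszk}. This gives the two algorithms required by
Proposition~\ref{prop:known}a). They use the circuits only as black boxes.

{\em Necessity.} If \eqref{eq:cond} fails, then $\Pi\log n\to0$ along an infinite set
$\mathcal N$, on which we may assume $\Pi\le1$. Put $\zeta=\frac12(\alpha-\beta)^2$, so that
$\zeta\ge1/\poly(n)$. From $\Pi\le1$ we get $\min\{\beta,1-\alpha\}\ge2\zeta$. Passing to the
thresholds $(\alpha+\zeta,\beta-\zeta)$ therefore changes each of the four factors in
\eqref{eq:Pi} by a factor of at most $2$. Let $\mu_0,\mu_1$ be given by
Theorem~\ref{thm:ineq}b) for these thresholds, with $m=\lfloor1/(400\Pi)\rfloor$, and let
$b=\lfloor n^{1/3}\rfloor$. Along $\mathcal N$, both $2^{-m}$ and $M^{-1/2}$ vanish faster
than every inverse polynomial in $n$.

Enumerate all pairs of randomized oracle algorithms with polynomial clocks. We build the
oracle in stages, defeating one pair at each stage. At the start of a stage, finitely many
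oracle values have been fixed. Choose a large $n\in\mathcal N$ for which no string of length
$3b$ has been fixed. Use these strings to store the bits of a table $O$, and provisionally
set all other unfixed values to $0$. The samplers \eqref{eq:samplers} are computed by oracle
circuits of description length $O(b^2\log b)$. Padding them gives an instance $x_n$ of length
$n$, whose description does not depend on $O$.

By \eqref{eq:conc} and Markov's inequality, $x_n$ is a yes instance under $\mu_1$, and a no
instance under $\mu_0$, except with probability at most $2/(\zeta\sqrt M)$. Suppose that the
current pair satisfied the entropy conditions of Proposition~\ref{prop:known}a) on $x_n$ for
every table. Its output lengths are polynomial in $n$, so
\begin{align}
H_{\mu_1}(Y_+|O)-H_{\mu_1}(Y_-|O)&\ge1-o(1),\\
H_{\mu_0}(Y_+|O)-H_{\mu_0}(Y_-|O)&\le-1+o(1).
\end{align}
By Theorem~\ref{thm:tool}, the two left sides differ by at most
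$\poly(n)\,(2^{-m}+M^{-1/2})=o(1)$. This is a contradiction for large $n$.

Hence there is a table for which $x_n$ satisfies the promise and the pair fails. Fix this
table, together with the provisional values at all strings of length up to the larger of $n$
and the running times on $x_n$. Relative to the oracle obtained after all stages, no pair of
algorithms satisfies Proposition~\ref{prop:known}a) for $\SD_{\alpha,\beta}$.
\end{IEEEproof}

\begin{example}
If $\alpha$ and $\beta$ stay away from $0$ and $1$, then \eqref{eq:cond} reduces to
\eqref{eq:HL}, which is therefore optimal for relativizing proofs. In particular, there is an
oracle relative to which $\SD_{1/2+1/(4n),\,1/2}\notin\SZK$. Relative to the same oracle, this
problem reduces to a comparison of von Neumann entropies: Theorem~\ref{thm:main} applies
because the gates of a classical oracle are real. Near the endpoints, \eqref{eq:cond} is
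weaker than both \eqref{eq:square} and \eqref{eq:HL}. For instance, it holds when
$\alpha\asymp1/n$ and $\beta\asymp(\log n)/n^2$.
\end{example}

\begin{remark}
Theorem~\ref{thm:szk} does not exclude a classical reduction that exploits the code of the
samplers. Excluding all reductions would prove $\mathsf P\ne\mathsf{NP}$, since $T$ can be
estimated to inverse-polynomial accuracy by approximate counting with an $\mathsf{NP}$ oracle.
\end{remark}

\section{Summary}

Inequalities such as \eqref{eq:JS} determine the total variation distance from entropies
only up to a square root. We have found the cost of removing this loss, using two basic
tools. The first recovers the spectrum of a Hermitian matrix from entanglement entropies
(Section~\ref{sec:quantum}). The second bounds the dependence of the output entropy of an
arbitrary algorithm on a hidden prior (Section~\ref{sec:classical}). They yield:
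\begin{itemize}
\item representations of polynomial cost, by von Neumann entropies, for the trace distance,
the fidelity and $f$-divergences with H\"older behavior at the endpoints;
\item polarization of the trace distance from every inverse-polynomial gap, and the equality
$\mathsf{QIP}_{\rm bit}=\QSZK$;
\item the optimal cost $2^{\Theta(1/\varepsilon)}$ for Shannon entropies, and the necessity of
analyticity for polynomial cost;
\item the exact set of admissible thresholds for which Statistical Difference is in $\SZK$
relative to every oracle.
\end{itemize}

\appendices

\section{Proof of Lemma~\ref{lem:sketch}}\label{app:sketch}

Write $R=R_\sigma$ and $R'=R_{\sigma'}$. The symmetric matrix $W=RR^*-I$ has zero diagonal.
By $4$-wise independence, its entries above the diagonal are centered and uncorrelated, and
each has variance $1/d$. Let $Z$ be a fixed matrix with $2^n$ columns, and let $N=Z^*Z$.
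Using $|N_{rr'}|^2\le N_{rr}N_{r'r'}$,
\begin{align}
\E\|ZRR^*Z^*-ZZ^*\|_2^2=\E\tr(WNWN)
\le\frac1d\sum_{r\ne r'}\bigl(N_{rr}N_{r'r'}+|N_{rr'}|^2\bigr)
\le\frac2d\|Z\|_2^4 .\label{eq:var}
\end{align}
Similarly, $\|ZR\|_2^2=\tr N+\tr WN$ and
$\E(\tr WN)^2\le\frac2d\sum_{r\ne r'}|N_{rr'}|^2$, so
\begin{align}\label{eq:norms}
\E\|ZR\|_2^2=\|Z\|_2^2,\qquad\E\|ZR\|_2^4\le3\|Z\|_2^4 .
\end{align}
Applying \eqref{eq:norms} on each side proves the first claim of the lemma.

We also need a known inequality of Powers--St\o rmer type: for $A,B\ge0$,
\begin{align}\label{eq:sqrt}
\|\sqrt A-\sqrt B\|_4^4\le\|A-B\|_2^2 .
\end{align}
To verify it, let $x$ be a unit eigenvector of $\sqrt A-\sqrt B$ with eigenvalue $\lambda$.
Then
\begin{align}
|x^*(A-B)x|=|\lambda|\;x^*(\sqrt A+\sqrt B)x\ge\lambda^2 .
\end{align}
Squaring and summing over an orthonormal eigenbasis gives \eqref{eq:sqrt}.

Let $Y=[X_0R\;\;X_1R]$ and $\rho_b'=X_bRR^*X_b^*$. By Lemma~\ref{lem:count}b), in comparing
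$\Gamma(X/\sqrt s)$ with $\Gamma(Y/\sqrt s)$ we may replace $X$ and $Y$ by
\begin{align}\label{eq:pair1}
D=\bigl[\sqrt{\rho_0}\;\;\sqrt{\rho_1}\,\bigr],\qquad
D'=\bigl[\sqrt{\rho_0'}\;\;\sqrt{\rho_1'}\,\bigr].
\end{align}
In comparing $\Gamma(Y/\sqrt s)$ with $\Gamma(\widehat X_\omega/\sqrt s)$, where
$\widehat X_\omega=R'^*Y$, we may likewise replace $Y$ and $\widehat X_\omega$ by
\begin{align}\label{eq:pair2}
D=(Y^*Y)^{1/2},\qquad D'=(Y^*R'R'^*Y)^{1/2},
\end{align}
each split into two blocks of $d$ columns. In both cases,
\begin{align}\label{eq:both}
\E\|D-D'\|_4^4\le\frac Cd,\qquad\E\bigl[\|D\|_2^2+\|D'\|_2^2\bigr]=4 .
\end{align}
For \eqref{eq:pair1}, this follows from \eqref{eq:var}--\eqref{eq:sqrt} with $Z=X_b$. For
\eqref{eq:pair2}, condition on $R$, take $Z=Y^*$, and use $\E\|Y\|_2^4\le12$. By
\eqref{eq:stable}, \eqref{eq:both} and H\"older's inequality, each comparison contributes at
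most $C\delta^{-1}s^{-5/4}d^{-1/4}$ in expectation. This proves \eqref{eq:sketch}.

\section{Proof of Theorem~\ref{thm:ineq}}\label{app:ineq}

\subsection{Proof of Theorem~\ref{thm:ineq}a)}

Let $m=8k+1$, let $\mathcal T_m$ be the Chebyshev polynomial of degree $m$, and define
\begin{align}
q(x)=\Bigl(\frac{\mathcal T_m(x)}x\Bigr)^2,\qquad
p_k(x)=x\,\frac{\int_0^xq}{\int_0^1q}.
\end{align}
Since $m$ is odd, $q$ is an even polynomial and $|\mathcal T_m(x)|=|\sin(m\arcsin x)|$.
Consequently,
\begin{align}\label{eq:qbounds}
q(x)\le\min\{m^2,x^{-2}\}\ \text{ on }(0,1],\qquad
q(x)\ge\frac{4m^2}{\pi^2}\ \text{ on }[0,1/m].
\end{align}
In particular $\int_0^1q\ge1$, so the coefficients of $p_k$ are $2^{O(k)}$. We claim that
\begin{align}\label{eq:odds}
(1-x)\int_0^xq\ge kx\int_x^1q,\qquad x\in[0,1].
\end{align}
If $x\ge1/m$, then \eqref{eq:qbounds} gives $\int_0^xq\ge4m/\pi^2\ge k$ and
$\int_x^1q\le(1-x)/x$. If $x\le1/m$, the left side of \eqref{eq:odds} is at least
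$\frac89\cdot\frac4{\pi^2}m^2x\ge\frac14m^2x$, while the right side is at most $2kmx$. This
proves \eqref{eq:odds}. Together with $q\ge0$, it yields
\begin{align}\label{eq:dom}
\frac{kx^2}{1+(k-1)x}\le p_k(x)\le x,\qquad x\in[0,1].
\end{align}
The left side of \eqref{eq:dom} is convex. Substituting $x=|\Theta|$ and applying Jensen's
inequality gives \eqref{eq:ineq}.

\subsection{Proof of Theorem~\ref{thm:ineq}b)}

Let $k=4m$ and $t=\frac{5(\alpha-\beta)}{2(1-\beta)}$. Since $\Pi$ is at least
$\frac{\alpha-\beta}{1-\beta}$ and at least $\frac{(\alpha-\beta)^2}{\beta(1-\beta)}$, the
assumption on $m$ gives
\begin{align}\label{eq:tk}
kt\le\tfrac12,\qquad(1-\beta)\,kt^2\le\beta .
\end{align}
Let $r$ be an odd polynomial of degree at most $m$, with maximum modulus $\|r\|$ on
$[-\frac12,\frac12]$. Bernstein's inequality for the trigonometric polynomial
$r(\frac12\sin\phi)$ shows that
\begin{align}
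|r(x)|\le m\arcsin(2|x|)\,\|r\|\le\pi m|x|\,\|r\|,\qquad|x|\le\tfrac12 .
\end{align}
Hence $\|r\|$ is attained on $\mathcal I=[\frac1k,\frac12]$, and
$|r(t)|\le kt\max_{\mathcal I}|r|$. By the Hahn--Banach and Riesz theorems, there is a signed
measure $\lambda$ on $\mathcal I$, of total variation at most $kt$, with
$r(t)=\int r\,\dd\lambda$ for all such $r$. The signed measure $w(\dd x)=(t/x)\lambda(\dd x)$
satisfies
\begin{align}\label{eq:w}
|w|(\mathcal I)\le k^2t^2\le\tfrac14,\qquad
\int x\,\dd|w|\le kt^2\le\tfrac t2,\qquad
\int x^j\,\dd w=t^j\quad(j\text{ even},\;2\le j\le m+1).
\end{align}
Let $w=w^+-w^-$ be its Jordan decomposition, and let $\delta_x$ denote the unit mass at $x$.
The measures $\frac45w^+$ and $\frac45(\delta_t+w^-)$ have mass at most $1$. Complete them to
probability measures $\nu_0$ and $\nu_1$ on $[0,\frac12]$ by adding atoms at $0$. By
\eqref{eq:w}, their even moments agree up to order $m+1$, and their means $a_0,a_1$ satisfy
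\begin{align}
a_0\le kt^2,\qquad a_1-a_0\ge\tfrac25t=\frac{\alpha-\beta}{1-\beta}.
\end{align}
By \eqref{eq:tk}, the number $\beta'=\beta-(1-\beta)a_0$ lies in $[0,\beta]$. Let $\mu_i$ be
the symmetrization about $0$ of
\begin{align}
(1-\beta)\,\nu_i+\beta'\delta_1+(\beta-\beta')\,\delta_0 .
\end{align}
The first two relations in \eqref{eq:priors} hold by construction. The moments of $\mu_0$
and $\mu_1$ agree up to order $m+1$. Those of higher order $j$ differ by at most $2^{-j}$,
because $\nu_0$ and $\nu_1$ are supported in $[0,\frac12]$.

\section{Proof of Lemma~\ref{lem:interp}}\label{app:interp}

Let $N_\lambda$ be a sign with mean $\lambda$, independent of $(B,Z)$. Then
\begin{align}\label{eq:series}
\psi(\lambda)\triangleq H(BN_\lambda,Z)-H(Z)
=\E\,h\Bigl(\frac{1+\lambda\Theta}2\Bigr)
=\log2-\sum_{j\ge1}\frac{\E\,\Theta^{2j}}{2j(2j-1)}\,\lambda^{2j}.
\end{align}
Each random variable on the left is generated with one evaluation of a sampler. Let $r\ge m$.
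Interpolate $\psi$ at the points $\lambda_i=i/(32r)$, $0\le i\le r$, with the Lagrange
polynomials
\begin{align}
\prod_{l\ne i}\frac{32r\lambda-l}{i-l}=\sum_{j=0}^rw_{ij}\lambda^j .
\end{align}
Their coefficients satisfy
\begin{align}
\sum_i|w_{ij}|\le32^j\sum_i\frac{(2r)^r}{i!\,(r-i)!}=32^j\,\frac{(4r)^r}{r!}\le32^j\,16^r .
\end{align}
At each $\lambda_i$, the function $\psi$ differs from its Taylor polynomial of degree $r$ by
at most $32^{-r}$. Therefore, for $j\le m$, the sum $\sum_iw_{ij}\psi(\lambda_i)$ is within
$32^m2^{-r}$ of the $j$th Taylor coefficient of $\psi$. Take $r=O(m+\log(1/\varepsilon))$. By
\eqref{eq:series}, $\E\,p(\Theta)$ is then within $\varepsilon/2$ of $p(0)$ plus a
combination of the $\psi(\lambda_i)$ with total weight $(2^m/\varepsilon)^{O(1)}$.
Remarks~\ref{rem:combine} and~\ref{rem:round} complete the proof.

\end{document}
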